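\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\FOg}{\mathbf{FOg}}
\newcommand{\CNM}{\mathbf{CNM}}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\Gmot}{G_{\mathrm{mot}}}
\newcommand{\GOg}{G_{\mathrm{Og}}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
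\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\gr}{gr}

\newtheorem{thr}{Theorem}[section]
\newtheorem{lmm}[thr]{Lemma}
\newtheorem{prp}[thr]{Proposition}
\theoremstyle{definition}\newtheorem{dfn}[thr]{Definition}
\theoremstyle{remark}\newtheorem{rmk}[thr]{Remark}
\numberwithin{equation}{section}

\title[The filtered Ogus realisation of modular motives]{Full faithfulness of the filtered Ogus realisation for modular motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the filtered Ogus realisation over a number field is fully faithful on the Tannakian category of mixed motives generated by the newforms without complex multiplication, of all weights and levels, and by the $1$-motives with modular or CM abelian part. This category contains motives which are not of abelian type. We deduce cases of the Ogus analogue of the Tate conjecture in every codimension.
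\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a number field and $X$ a smooth projective $K$-variety. The de\thinspace Rham cohomology of $X$, with its crystalline Frobenius operators at almost all places, is an object $H^i_\FOg(X)$ of the filtered Ogus category $\FOg(K)$. The analogue of the Tate conjecture, which goes back to Ogus \cite{Ogu82}, asks for the surjectivity of the cycle class maps
\[
c^r_\FOg:\CH^r(X)\otimes\Q\to\Hom_{\FOg(K)}(\one,H^{2r}_\FOg(X)(r)).
\]

Chiarellotto, Lazda and Mazzari \cite{CLM} have extended this cohomology theory to a realisation $R_\FOg:\DM_{gm}(K)\to D^b(\FOg(K))$. It is derived from a faithful exact tensor functor
\[
H_\FOg:\CNM_K\to\FOg(K)
\]
on Nori motives. The functor $R_\FOg$ is not fully faithful \cite{CM}, and the natural form of Ogus's conjecture for mixed motives is that $H_\FOg$ is. This is known for morphisms between $1$-motives \cite{ABVB}, \cite[Proposition 5.1]{CLM}, as a consequence of Bost's algebraicity theorem \cite{Bos01}, and for divisor classes on K3 surfaces \cite[Theorem 6.1]{CLM}. Results for all tensor constructions were obtained by Ogus for CM abelian varieties and Fermat hypersurfaces \cite[Theorem 4.16]{Ogu82}, and by Tang \cite{Tan18} for several classes of abelian varieties. We know of no result of this kind for a Tannakian category whose pure objects are not all of abelian type. Our main result is the following.

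\begin{thr}\label{main}
Let $\cT_K\subset\CNM_K$ be the Tannakian subcategory generated by
\begin{enumerate}
\item the motives of the newforms without complex multiplication, of any level and any weight $k\geq2$;
\item the $1$-motives over $K$ whose abelian part is geometrically isogenous to a product of CM abelian varieties and of factors of the Jacobians $J_1(N)$.
\end{enumerate}
Then $H_\FOg:\cT_K\to\FOg(K)$ is fully faithful.
\end{thr}

In (1) we mean the motives $W^\circ(N,k)$ of \S\ref{ssec:basic}. For these the morphisms in question are given by algebraic cycles.

\begin{thr}\label{tate}
Let $X/K$ be smooth and projective. Suppose that the homological motive of $X_{\overline K}$ is a direct summand of a sum of Tate twists of tensor products of motives $W^\circ(N,k)$. Then $c^r_\FOg$ is surjective for every $r$.
\end{thr}

For example, $X$ may be any product of elliptic modular surfaces over curves $X_1(N)$, $N\geq5$, where all prime factors of the levels are $\equiv1\bmod4$. The geometric genera of these surfaces are unbounded.

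The proof compares the motivic Galois group with the subgroup generated by the Frobenius operators. As in \cite{Tan18}, the $\ell$-adic theory shows that this subgroup has maximal rank. The problem is then to rule out a Frobenius stable splitting of the de\thinspace Rham realisation of a newform into two lines. In weight two this follows from Bost's theorem. In higher weight there is no algebraic group to which that theorem could be applied. Instead we show that a splitting produces a weakly holomorphic modular form whose coefficients satisfy impossible congruences (Theorem \ref{key}). The passage to mixed motives is Theorem \ref{unip}, which holds for arbitrary $1$-motives.

Theorem \ref{key} is related to the conjecture that no holomorphic modular form has an integral primitive \cite{PZ}. The closest work is the recent preprint \cite{Ord26}, where a denominator estimate shows that a positive proportion of primes are ordinary for $\Delta$. For the form $\Delta$ itself this is stronger than Theorem \ref{key}, but we need forms with poles at the cusps, in all weights and levels. In our proof, the idea of turning one hypothetical function into many by Hecke translation comes from Calegari--Dimitrov--Tang \cite{CDT}. We bound a determinant from below using its reductions at many primes, as in the global determinant method \cite{Sal23}.

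The conjecture for all Nori motives remains open. Even for modular forms two questions are left unanswered here: we do not treat CM newforms of weight $k\geq3$, and we do not prove that the image of $\cT_K$ is closed under subobjects (Remark \ref{sub}).

\subsection{Notations and conventions}
We fix $\Qb\subset\C$. `Almost all' means all but finitely many, and densities of sets of primes are natural densities. Motives have rational coefficients, and $\langle M\rangle$ is the Tannakian subcategory generated by $M$, subquotients included. We regard $1$-motives as Nori motives \cite{AB15}. A de\thinspace Rham class over $\Qb$ is \emph{algebraic} if it is a $\Qb$-linear combination of classes of cycles defined over $\Qb$. We write $q=e^{2\pi i\tau}$ and $\theta=q\,d/dq$, and $j$, $\Delta$, $E_w$ are the usual modular function and forms of level one.

\section{The Ogus group}\label{sec:group}

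An object of $\FOg(K)$ is a finite dimensional $K$-vector space $V$, together with a semilinear automorphism $\phi_v$ of $V\otimes K_v$ for almost all finite places $v$, and a filtration by Frobenius weights \cite[\S2]{CLM}. A morphism $\one\to V$ is a vector fixed by almost all $\phi_v$; we call it an \emph{Ogus class}. Since our categories are rigid and $H_\FOg$ is faithful, Theorem \ref{main} says that every Ogus class of an object $M$ of $\cT_K$ comes from a morphism $\one\to M$.

For $M\in\CNM_\Q$ let $\Gmot(M)\subset\GL(M_\dR)$ be the Tannaka group of $\langle M\rangle$ for the de\thinspace Rham fibre functor. By Chevalley's theorem it is the stabiliser of a submotive of some tensor construction on $M$. Hence $\phi_p\in\Gmot(M)(\Q_p)$ for almost all $p$.

\begin{dfn}
The \emph{Ogus group} $\GOg(M)$ is the smallest closed $\Q$-subgroup of $\Gmot(M)$ which contains $\phi_p$ for almost all $p$.
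\end{dfn}

It exists by noetherianity. For $M'\in\langle M\rangle$, a vector of $M'_\dR$ is fixed by $\GOg(M)$ if and only if it is an Ogus class. Likewise a subspace is stable under $\GOg(M)$ if and only if it is stable under almost all $\phi_p$.

We use the following facts about Nori motives.
\begin{enumerate}
\item[(N1)] The category $\CNM_F$ of a subfield $F\subset\C$ does not depend on the embedding, and morphisms over $\Qb$ are defined over number fields. The group $\Gmot(M_{\Qb})$ is normal of finite index in $\Gmot(M)_{\Qb}$, and the objects of $\langle M\rangle$ on which it acts trivially are Artin motives \cite[Chapter 9]{HMS}.
\item[(N2)] Over an algebraically closed subfield of $\C$, the motivic Galois group of a $1$-motive is its Mumford--Tate group. In particular the Hodge realisation is fully faithful on the Tannakian category generated by $1$-motives \cite{And21}.
\item[(N3)] The functor $H_\FOg$ is fully faithful on $1$-motives over any number field, and in particular on Artin motives \cite{ABVB}, \cite[Proposition 5.1]{CLM}.
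\end{enumerate}

\section{Motives of modular forms}

\subsection{The basic construction}\label{ssec:basic}
Let $N\geq5$, $k\geq2$ and $\Gamma=\Gamma_1(N)$. We use the model of $X_1(N)$ which classifies embeddings of $\mu_N$, so that the cusp $\infty$ is rational. Let $W(N,k)$ be Scholl's motive of cusp forms of weight $k$ on this curve \cite{Sch90}. It is cut out of the cohomology in degree $k-1$ of a Kuga--Sato variety by a self-transpose algebraic projector, and $W(N,2)=h^1(J_1(N))$.

After extension of the coefficients to $\Qb$, Hecke correspondences over $\Q$ decompose $W(N,k)$ into motives of rank two. Up to isomorphism these are indexed by the newforms $f=\sum a_n(f)q^n$ of weight $k$ and level dividing $N$. We denote their de\thinspace Rham realisations by $V_f\subset W(N,k)_\dR\otimes\Qb$ and their $\ell$-adic realisations by $\rho_f$. Up to roots of unity, the trace and determinant of $\phi_p$ on $V_f\otimes_\Q\Q_p$ are $a_p(f)$ and $p^{k-1}$ \cite[Theorem 1.2.4]{Sch90}.

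Let $W^\circ(N,k)$ be the direct summand of $W(N,k)$ belonging to the newforms without complex multiplication. For such a form, $\rho_f$ is irreducible on every open subgroup of $\Gal(\Qb/\Q)$ \cite[\S4]{Rib77}, so the Zariski closure of its image contains $\SL_2$. Moreover the primes with $a_p(f)=0$ have density zero \cite[\S7]{Ser81}.

\begin{rmk}
For $k\geq3$ a non-zero $W^\circ(N,k)$ is not of abelian type. Indeed the Hodge--Tate weight $k-1$ occurs in the Lie algebra of its $\ell$-adic monodromy group, whereas only $0$ and $\pm1$ occur for motives of abelian type.
\end{rmk}

\subsection{Frobenius and $q$-expansions}\label{ssec:frob}
Let $M^!_w$ be the space of weakly holomorphic forms of weight $w$ on $\Gamma$ with rational $q$-expansion. Let $S_w^!\subset M_w^!$ consist of the forms with no constant term at any cusp. By \cite{Sch85} and \cite[\S2]{KS} there is an isomorphism
\[
W(N,k)_\dR\cong S_k^!/\theta^{k-1}M^!_{2-k},
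\]
under which the step $F^{k-1}$ of the Hodge filtration is the space of cusp forms. Fix a lattice $L$ in this space, spanned by the classes of some forms. For almost all $p$ the following hold.
\begin{enumerate}
\item[(F1)] The operator $\phi_p$ preserves $L\otimes\Z_p$ and maps $F^{k-1}\cap L$ into $p^{k-1}L\otimes\Z_p$ \cite{Maz73}.
\item[(F2)] The $q$-expansion map $L\otimes\Z_p\to\Z_p((q))/\theta^{k-1}\Z_p((q))$ intertwines $\phi_p$ with $\sum c(n)q^n\mapsto p^{k-1}\sum c(n)q^{pn}$ \cite[\S2]{KS}.
\end{enumerate}
In \cite{Sch85,KS} the Frobenius is defined on the cohomology of the curve with coefficients in an $F$-crystal. The Leray spectral sequence identifies it with that of the Kuga--Sato variety.

\subsection{Twists}
The next lemma is well known; compare \cite{Rib80,BG03}.

\begin{lmm}\label{twist}
Let $f$ be a newform of weight $k$ without complex multiplication.
\begin{enumerate}
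\item If $f'$ is the newform attached to a twist of $f$ by a Dirichlet character, there is an algebraic isomorphism $V_f\to V_{f'}$.
\item The line of alternating tensors in $(V_f\otimes V_f)(k-1)$ consists of algebraic classes.
\end{enumerate}
\end{lmm}
\begin{proof}
Let $\chi$ be the character, primitive of conductor $d$. The non-zero form $\sum\chi(n)a_n(f)q^n$ is a linear combination of the $f(\tau+u/d)$, $u\in\Z$. These translations are induced by isogenies of universal elliptic curves, hence by correspondences over $\Qb$ between Kuga--Sato varieties. The form lies in a sum of copies of $V_{f'}$, so projection to one of them gives a non-zero algebraic map $V_f\to V_{f'}$. Its $\ell$-adic realisation commutes with an open subgroup of $\Gal(\Qb/\Q)$, and so it is an isomorphism.

The projector onto $V_f$ is a non-zero algebraic class in $V_f\otimes W(N,k)_\dR(k-1)$. It has a non-zero component in some $(V_f\otimes V_{f'})(k-1)$. Then $\rho_{f'}$ is a Tate twist of $\rho_f^\vee$, so $f'$ is a twist of $f$. By (1) there is a non-zero algebraic class in $(V_f\otimes V_f)(k-1)$. Its $\ell$-adic realisation is fixed by $\SL_2$, so it is alternating.
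\end{proof}

\section{Primitives of modular forms}

In this section we prove the Diophantine statement on which Theorem \ref{main} rests. We keep $\Gamma=\Gamma_1(N)$, put $m=[\SL_2(\Z):\Gamma]$, and assume $k\geq3$.

\begin{thr}\label{key}
Let $g=\sum c(n)q^n\in S_k^!$ have integer coefficients, and suppose that $g\notin\theta^{k-1}M^!_{2-k}$. Let $\cB$ be the set of primes $p$ such that $p^2\nmid c(pn)$ for some $n$. Then $\cB$ has positive lower density.
\end{thr}

We shall study the primitive
\[
I=\sum_{n\neq0}\frac{c(n)}{n}q^n .
\]
It gives rise to arbitrarily many functions which are linearly independent over $\C[j]$. Modulo a prime $p\notin\cB$, on the other hand, long initial segments of all of them agree with modular forms of weight $(k-2)p$ on $\Gamma$.

For $R=\C$, or $R=\F_p$ with $p\nmid 6N$, let $M_w(R)$ be the space of holomorphic forms of weight $w$ on $\Gamma$ over $R$, and put $M_w^e(R)=\Delta^{-e}M_{w+12e}(R)$. Its elements are determined by their $q$-expansions. When $w+12e\geq2$, those over $\F_p$ lift to characteristic zero \cite[\S12.3]{DI}. The Hodge bundle has degree $m/24$, so
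\begin{equation}\label{dim}
\dim M_w^e(R)\leq \frac{m}{24}(w+12e)+1 .
\end{equation}
Fix $e\geq1$ with $g\in M_k^e(\C)$.

\subsection{Reduction modulo $p$}
The following is a piece of Tate's theory of $\theta$-cycles \cite{Joc82}.

\begin{lmm}\label{modp}
Let $p>k$ be a prime with $p\nmid 6N$ and $p\notin\cB$. Then $\theta^{p-2}g \bmod p$ is the $q$-expansion of an element of $M^e_{(k-2)p}(\F_p)$.
\end{lmm}
\begin{proof}
Modulo $p$, the forms $E_{p-1}$ and $E_{p+1}$ have $q$-expansions $1$ and $E_2$. The zeros of $E_{p-1}$ are simple, and are neither cusps nor zeros of $E_{p+1}$ \cite{Kat77}. For $h\in M_w^e(\F_p)$ the Serre derivative $\partial h=\theta h-\frac{w}{12}E_2h$ lies in $M^e_{w+2}(\F_p)$. So
\[
\Theta h=E_{p-1}\,\partial h+\frac w{12}E_{p+1}h\in M^e_{w+p+1}(\F_p)
\]
has $q$-expansion $\theta h$. If $p\nmid w$ and $E_{p-1}\nmid h$, then $E_{p-1}\nmid\Theta h$.

The form $\Theta^{p-2}g$ has weight $k-2+p(p-1)$. Write it as $E_{p-1}^{p-n}h$ with $0\leq n\leq p$ and $n$ minimal, so that $h$ has weight $w=k-2+n(p-1)$. Suppose $n>k-2$. Then $E_{p-1}\nmid h$, and $w\equiv k-2-n\not\equiv0\bmod p$ because $k\geq3$. Hence $E_{p-1}\nmid\Theta h$. But $\theta^{p-1}g\equiv g$ since $p\notin\cB$, so $\Theta h=E_{p-1}^{n+1}g$, a contradiction. Thus $n\leq k-2$, and $E_{p-1}^{k-2-n}h$ is the required form.
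\end{proof}

\subsection{Hecke translates}
Let $\ell\equiv1\bmod N$ be a prime. The matrices
\[
\alpha_i=\begin{pmatrix}1&i\\0&\ell\end{pmatrix}\quad(0\leq i<\ell),\qquad \alpha_\infty=\begin{pmatrix}\ell&0\\0&1\end{pmatrix}
\]
represent $\Gamma\backslash\Gamma\alpha_0\Gamma$, and the letter $\alpha$ will run over them. For an integer matrix $\beta$ of determinant $\ell$ with bottom row $(c,d)$, put $g_\beta(\tau)=\ell^{k-1}(c\tau+d)^{-k}g(\beta\tau)$. Put also
\[
I_{\alpha_i}(\tau)=I(\alpha_i\tau),\qquad I_{\alpha_\infty}(\tau)=\ell^{k-2}I(\ell\tau).
\]
Then $\theta I_\alpha=g_\alpha$. For $\gamma\in\SL_2(\Z)$ with bottom row $(c,d)$ it follows that
\begin{equation}\label{transf}
\theta(I_\alpha\circ\gamma)=(c\tau+d)^{k-2}g_{\alpha\gamma}.
\end{equation}
With the usual operators $U_\ell$ and $V_\ell$ on $q$-series, define
\begin{equation}\label{psi}
\psi_b=\sum_\alpha j(\alpha\tau)^bI_\alpha=(\ell U_\ell+\ell^{k-2}V_\ell)(j^bI)\in\Q((q)),\qquad 1\leq b\leq\ell .
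\end{equation}
For a polynomial $F(X,Y)=\sum_{b=1}^\ell R_b(X)Y^b$ we write $F_\beta(\tau)=F(j(\tau),j(\beta\tau))$, so that
\[
\sum_bR_b(j)\psi_b=\sum_\alpha F_\alpha I_\alpha .
\]

\begin{lmm}\label{indep}
If $\ell$ is large enough, $\psi_1,\dots,\psi_\ell$ are linearly independent over $\C[j]$.
\end{lmm}
\begin{proof}
Let $\Gamma'=\Gamma\cap\Gamma(\ell)$. The $g_\alpha$ and the $F_\alpha$ are modular for $\Gamma'$, of weights $k$ and $0$. Let $\cP$ be the space of complex polynomials of degree at most $k-2$, with the action $Q|\gamma=(c\tau+d)^{k-2}Q(\gamma\tau)$. A form $h$ of weight $k$ on $\Gamma'$, holomorphic on the upper half plane, has a period class $[h]\in H^1(\Gamma',\cP^\vee)$. It is represented by the integrals $\int_{\tau_0}^{\gamma\tau_0}hQ\,d\tau$.

We first claim that in any relation $\sum\lambda_\alpha[g_\alpha]=0$ the $\lambda_\alpha$ are all equal. The relations form a $\Gamma$-submodule of $\C^{\ell+1}$. The group $\Gamma$ permutes the cosets $\Gamma\alpha$ as it permutes $\mathbb{P}^1(\F_\ell)$, hence doubly transitively. So a submodule either consists of constant vectors or contains all vectors of sum zero, and it suffices to show that $[g_{\alpha_0}]\neq[g_{\alpha_1}]$.

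The de\thinspace Rham class of $g$ is non-zero, so $[g]\neq0$. By the Eichler--Shimura isomorphism \cite[\S12.2]{DI} we have $[g]=[f_1]+\overline{[f_2]}$, for cusp forms $f_1,f_2$ on $\Gamma$ which are not both zero. This isomorphism is compatible with restriction and with the action of the $\alpha$. Thus $[g_{\alpha_0}]=[g_{\alpha_1}]$ would give $f_i(\tau/\ell)=f_i((\tau+1)/\ell)$ for $i=1,2$, and both forms would be power series in $q^\ell$. This fails for large $\ell$, which proves the claim.

Now suppose that $\sum F_\alpha I_\alpha=0$. Fix a point $\tau_1$, and put
\[
\lambda_\alpha=F_\alpha(\tau_1),\qquad I_*=\sum\lambda_\alpha I_\alpha,\qquad g_*=\sum\lambda_\alpha g_\alpha .
\]
Let $\C[\Gamma']$ act on functions by composition, and let $t\in\C[\Gamma']$ satisfy $1|t=0$ in $\cP$. By \eqref{transf} each $I_\alpha\circ t$ is constant. Also $\sum F_\alpha\cdot(I_\alpha\circ t)=0$, and evaluation at $\tau_1$ gives $I_*\circ t=0$. Since $\cP$ is irreducible, the rule $1|t\mapsto I_*\circ t$ therefore defines a $\Gamma'$-equivariant map $J$ from $\cP$ to holomorphic functions, with $\theta J(Q)=Qg_*$. Hence
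\[
2\pi i\int_{\tau_0}^{\gamma\tau_0}g_*Q\,d\tau=J(Q|\gamma)(\tau_0)-J(Q)(\tau_0),
\]
which says that $[g_*]=0$.

By the claim, the polynomial $F(j(\tau_1),Y)$ takes the same value at the $\ell+1$ points $j(\alpha\tau_1)$. These are distinct for general $\tau_1$. The polynomial has degree at most $\ell$ and no constant term, so it vanishes. Thus $F=0$.
\end{proof}

\subsection{A zero estimate}
Put $R_0=km(\ell+1)$ and $e'=\ell(\ell+e)$. We use the classical Wronskian argument.

\begin{lmm}\label{zero}
Let $D$ be large enough in terms of $g$ and $\ell$. Then a non-zero linear combination $s$ of the $j^a\psi_b$, with $0\leq a<D$ and $1\leq b\leq\ell$, has order at most $R_0D$ at $q=0$.
\end{lmm}
\begin{proof}
Write $s=\sum F_\alpha I_\alpha$, and let $\mathcal S$ be the span of the $s\circ\gamma$ for $\gamma\in\SL_2(\Z)$. By \eqref{transf}, $\mathcal S$ lies in the span of the functions $F_\beta\,h$ with $\det\beta=\ell$ and $\theta h\in\cP g_\beta$. Both $F_\beta$ and $g_\beta$ depend only on the coset $\Gamma\beta$, and there are $m(\ell+1)$ such cosets. For each of them $h$ ranges over a space of dimension $k$. So $R=\dim\mathcal S\leq R_0$.

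As $y=\operatorname{Im}\tau\to\infty$ in a vertical strip, we have $F_\beta=O(e^{2\pi(D+\ell^2)y})$ and $g_\beta=O(e^{2\pi\ell ey})$. So the elements of $\mathcal S$ and their derivatives are $O(y^{k}e^{2\pi(D+e')y})$.

Let $\mathcal W\neq0$ be the Wronskian of a basis of $\mathcal S$ containing $s$. It transforms under $\SL_2(\Z)$ with weight $R(R-1)$ and a character, whose order divides $12$. If $s$ has order $n$, the bounds above show that $\mathcal W^{12}$ has order at least $12(n-(R-1)(D+e'))$ at $q=0$. It is holomorphic on the upper half plane, so the valence formula bounds this order by $R(R-1)$. Thus
\[
n\leq(R_0-1)(D+e')+R_0^2/12,
\]
which is at most $R_0D$ for large $D$.
\end{proof}

\subsection{The determinant}
\begin{proof}[Proof of Theorem \ref{key}]
If $\operatorname{Im}\tau=y\leq1$, every $\SL_2(\Z)$-translate of $\tau$ has imaginary part at most $1/y$. So there is an absolute constant $c_0>0$ with $|j(\tau)|\leq e^{c_0/y}$ for such $\tau$. Put $c_1=c_0+2\pi$. Fix a prime $\ell\equiv1\bmod N$, with $\ell\geq4m$, for which Lemma \ref{indep} holds and
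\begin{equation}\label{choice}
\frac{\ell}{2km}>c_1\sqrt{R_0}.
\end{equation}
This is possible because $R_0$ is linear in $\ell$. From now on $D\to\infty$, and implied constants may depend on $g$ and $\ell$.

Put $r=\ell D$. By Lemmas \ref{indep} and \ref{zero} there are integers $n_1<\dots<n_r\leq R_0D$ such that the coefficients of $q^{n_1},\dots,q^{n_r}$ in the $r$ series $j^a\psi_b$ form a matrix of determinant $\delta\in\Q^\times$. Cauchy's inequality on the line $y=R_0^{-1/2}$ shows that each entry is $O(e^{c_1\sqrt{R_0}D})$. Hence
\begin{equation}\label{upper}
\frac1r\log|\delta|\leq c_1\sqrt{R_0}\,D+O(\log D).
\end{equation}

Put $x=\ell(R_0+2)D$ and $x_0=\ell D/km<x$. By \eqref{psi}, each entry is a $\Z$-linear combination of the numbers $c(n)/n$ with $0<|n|\leq x$. This gives
\[
\frac1r\,v_p(\delta)\log p\geq
\begin{cases}
-\log x&\text{if }p\leq\sqrt x,\\
-\log p&\text{if }\sqrt x<p\leq x\text{ and }p\in\cB,\\
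0&\text{otherwise.}
\end{cases}
\]

We can do better when $\sqrt x<p\leq x_0$ and $p\notin\cB$. In this case
\[
c(n)/n\equiv n^{p-2}c(n)\bmod p\qquad(0<|n|\leq x).
\]
Indeed, if $p\mid n$ then both sides vanish, since $p^2\mid c(n)$ and $p^2\nmid n$. So modulo $p$ the matrix is unchanged when we replace $I$ in \eqref{psi} by the form $h\in M^e_{(k-2)p}(\F_p)$ of Lemma \ref{modp}. On forms of weight $(k-2)p$ over $\F_p$ we have $\ell U_\ell+\ell^{k-2}V_\ell=\ell T_\ell$. The Hecke operator $T_\ell$ maps $M_w^{\ell+e}(\F_p)$ into $M_w^{e'}(\F_p)$, as one sees by lifting to characteristic zero. Therefore all the series $j^a\cdot\ell T_\ell(j^bh)$ lie in $M^{D+e'}_{(k-2)p}(\F_p)$. By \eqref{dim} the rank of the matrix modulo $p$ is, for large $D$, at most
\[
\frac{m}{24}\bigl(kx_0+12(D+e')\bigr)+1\leq\frac{r}{24}+mD\leq\frac r2 .
\]
It follows that $v_p(\delta)\geq r/2$.

Let $\vartheta(t)=\sum_{p\leq t}\log p$, and let $\vartheta_\cB(t)$ be the same sum over $p\in\cB$. Adding up our estimates, we get
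\[
\frac1r\log|\delta|\geq\frac12\bigl(\vartheta(x_0)-\vartheta(\sqrt x)-\vartheta_\cB(x)\bigr)-\vartheta_\cB(x)-\sqrt x\log x .
\]
Together with \eqref{upper} and the prime number theorem, this yields
\[
\frac32\,\vartheta_\cB(x)\geq\Bigl(\frac{\ell}{2km}-c_1\sqrt{R_0}-o(1)\Bigr)D .
\]
This holds for all large $D$, and $x/D$ is constant. By \eqref{choice} we conclude that $\liminf_{t\to\infty}\vartheta_\cB(t)/t>0$.
\end{proof}

\section{The Ogus group of a modular motive}

\begin{prp}\label{lines}
Let $f$ be a newform of weight $k\geq2$ without complex multiplication. There is no decomposition $V_f=\Lambda\oplus\Lambda'$ into lines such that $\phi_p$ preserves $\Lambda\otimes_\Q\Q_p$ and $\Lambda'\otimes_\Q\Q_p$ for a set of primes of density one.
\end{prp}
\begin{proof}
Suppose that there is one. Let $E$ be a number field over which the two lines and the projector onto $V_f$ are defined.

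First let $k=2$. We use the following form of Bost's theorem \cite[Theorem 2.3.3]{Tan18}: for an abelian variety $A/\Q$, an endomorphism of $H^1_\dR(A)$ commuting with $\phi_p$ for a set of primes of density one lies in $\End(A)\otimes\Q$. Apply it to the coordinates, in a $\Q$-basis of $E$, of the projector from $H^1_\dR(J_1(N))\otimes E$ onto $\Lambda$. We find that this projector lies in $\End(J_1(N))\otimes E$, contrary to the irreducibility of $\rho_f$.

Now let $k\geq3$. We may assume that $\Lambda$ is not the Hodge line $F^{k-1}V_f$. Choose a generator $f_0$ of the Hodge line over $E$, and a form $g=\sum c(n)q^n\in S_k^!\otimes E$, with $c(n)\in\mathcal O_E$, whose class generates $\Lambda$. Let $p$ be a large prime of our set, and put $\mathcal O=\mathcal O_E\otimes\Z_p$. Then $f_0$ and $g$ form a basis of a direct summand of $L\otimes\mathcal O$. By (F1),
\[
\phi_p(g)=ug,\qquad\phi_p(f_0)=p^{k-1}(u'f_0+u''g)\qquad\text{with }u,u',u''\in\mathcal O .
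\]
The determinant of $\phi_p$ is $p^{k-1}$ times a unit, so $u\in\mathcal O^\times$. By (F2),
\[
u\,c(pn)-p^{k-1}c(n)\in(pn)^{k-1}\mathcal O
\]
for all $n$. As $k\geq3$, it follows that $c(pn)\in p^2\mathcal O$.

Write $g=\sum\epsilon_ig_i$, where $(\epsilon_i)$ is a $\Z$-basis of $\mathcal O_E$ and the $g_i\in S_k^!$ have integer coefficients. Some $g_i$ has non-zero class, and its set $\cB$ has density zero. This contradicts Theorem \ref{key}.
\end{proof}

Let $K'$ be a number field and $C/\Q$ an abelian variety, possibly zero, with complex multiplication over $\Qb$. Consider a motive over $\Q$ of the form
\begin{equation}\label{P}
P=h^0(\operatorname{Spec}K')\oplus\Q(1)\oplus h^1(C)\oplus\bigoplus_sW^\circ(N_s,k_s).
\end{equation}
Let $f_1,\dots,f_n$ represent the newforms occurring in $P$ up to twist, and let $k(f_i)$ be their weights. By (N2) the group $Z=\Gmot((\Q(1)\oplus h^1(C))_{\Qb})$ is a torus. Let $\nu$ be its character on $\Q(1)$, and put
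\[
\bH=\Bigl\{(z,g_1,\dots,g_n)\in Z\times\prod_i\GL(V_{f_i}) : \det g_i=\nu(z)^{1-k(f_i)}\Bigr\}.
\]
This is a connected reductive group of rank $n+\dim Z$, with derived group $\SL_2^n$. The isomorphisms of Lemma \ref{twist}(1) give a faithful action of $\bH$ on $P_\dR\otimes\Qb$. Algebraic classes are fixed by $\Gmot(P_{\Qb})$, so (N1) and Lemma \ref{twist} give
\[
\GOg(P)^\circ_{\Qb}\subset\Gmot(P_{\Qb})\subset\bH .
\]

\begin{prp}\label{borel}
The group $\GOg(P)^\circ_{\Qb}$ contains a Borel subgroup of $\bH$. Consequently $\Gmot(P_{\Qb})$ is connected, and fixes every Ogus class of an object of $\langle P\rangle$.
\end{prp}
\begin{proof}
Write $G=\GOg(P)_{\Qb}$, and let $G_\ell$ be the $\ell$-adic monodromy group of $P$ over $\Qb_\ell$. We begin by computing ranks.

The group $G_\ell$ maps onto the group $\PGL_2$ attached to each $f_i$. Suppose its image in a product of two of these were a proper subgroup. By Goursat's lemma $\rho_{f_i}\cong\rho_{f_{i'}}\otimes\eta$ for a character $\eta$. Hodge--Tate weights show that $k(f_i)=k(f_{i'})$, and then determinants show that $\eta$ has finite order. This contradicts the choice of the $f_i$. Since $\PGL_2$ is simple, $G_\ell^\circ$ therefore maps onto $\PGL_2^n$. It also maps onto a torus of dimension $\dim Z$, by the Mumford--Tate conjecture for CM abelian varieties \cite{Poh68}. So its rank is at least $n+\dim Z$.

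The characteristic polynomials of the elements of a linear algebraic group form a set whose dimension is the rank of the identity component. For a connected group they are those of a maximal torus. The general case follows because raising the roots to a fixed power is a finite map. By \cite{KM74}, for almost all $p$ the characteristic polynomial of $\phi_p$ on $P$ is rational and equals that of the $\ell$-adic geometric Frobenius. These Frobenius elements are Zariski dense in $G_\ell$. Hence $G^\circ$ has rank at least $n+\dim Z$, and contains a maximal torus $T$ of $\bH$.

It follows that $\Lie G$ is the sum of $\Lie T$ and some root spaces. Suppose that it contains neither root space of the $i$-th factor $\SL_2$. Then $G^\circ$ preserves exactly two lines in $V_{f_i}$. The group $G$ commutes with the Hecke correspondences, so it acts on $V_{f_i}$ and permutes these lines. An element exchanging them has trace zero. Thus $\phi_p$ preserves both lines for almost all $p$ with $a_p(f_i)\neq0$. These primes have density one, contrary to Proposition \ref{lines}.

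So $\Lie G$ contains a root space from every factor, and $G^\circ$ contains a Borel subgroup $\mathbf B$ of $\bH$. Then $\Gmot(P_{\Qb})$ is parabolic in $\bH$, hence connected. Its quotient by $\mathbf B$ is complete, so it fixes every vector fixed by $\mathbf B$.
\end{proof}

\begin{rmk}\label{sub}
We have not excluded that the Hodge line of $V_f$ is stable under almost all $\phi_p$ when $k\geq3$. This is why we obtain a Borel subgroup and not the equality $\GOg=\Gmot$, which would be needed to control subobjects.
\end{rmk}

\section{The Ogus group of a \texorpdfstring{$1$}{1}-motive}

In this section there is no restriction on the abelian varieties. The first lemma follows the proof of reductivity in \cite[\S2.3]{Tan18}.

\begin{lmm}\label{subobj}
Let $B$ be a torus or an abelian variety over $\Q$. A subspace $V\subset h_1(B)_\dR$ stable under almost all $\phi_p$ equals $h_1(B')_\dR$ for a connected subgroup $B'\subset B$.
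\end{lmm}
\begin{proof}
Let $B$ be a torus, split by a finite Galois extension $K'$, with rational cocharacter space $Y$. Over $K'$ the realisation is $Y\otimes K'$, and $\phi_v$ is a scalar times the Frobenius of $K'_v$. By Chebotarev's theorem $V\otimes K'=Y'\otimes K'$ for a subspace $Y'\subset Y$. This subspace is Galois stable because $V$ is defined over $\Q$.

Let $B$ be an abelian variety, with universal vector extension $B^\natural$. Then $h_1(B)_\dR=\Lie B^\natural$, and $p\phi_p$ reduces to the $p$-th power map. By \cite[Theorem 2.3]{Bos01}, a Lie subalgebra closed under $p$-th powers modulo almost all $p$ is algebraic. So $V$ is the Lie algebra of a connected subgroup of $B^\natural$. Let $B'$ be the image of this subgroup in $B$. Since $B'^\natural$ has no non-zero homomorphism to a vector group,
\begin{equation}\label{sandwich}
h_1(B')_\dR\subset V\subset h_1(B')_\dR+F^0 ,
\end{equation}
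where $F^0=\ker(\Lie B^\natural\to\Lie B)$.

Dividing by $B'$, we may assume that $V\subset F^0$, and we must show that $V=0$. The annihilator $V^\perp\subset h_1(B^\vee)_\dR$ is Frobenius stable and contains $F^0$. By \eqref{sandwich} it equals $F^0+h_1(B_1)_\dR$ for some $B_1\subset B^\vee$. So $V=F^0h_1(B_2)_\dR$, where $B_2=(B^\vee/B_1)^\vee$.

The Hodge filtration of $B_2$ is thus stable under almost all $\phi_p$. For these $p$ the reduction of $B_2$ is ordinary \cite{Maz73}, and its Frobenius endomorphism lifts to $\End(B_{2,\Q_p})\otimes\Q$ by the theorems of Serre--Tate and Grothendieck--Messing. Let $K'$ be the field of definition of all endomorphisms of $B_2$. If $p$ splits completely in $K'$, this lift is central in $\End(B_{2,K'})\otimes\Q$. By Chebotarev's theorem $\Gal(\Qb/K')$ then has abelian image on the Tate module, and $B_2$ has complex multiplication by Faltings' theorem. A non-zero CM abelian variety has infinitely many supersingular primes, so $B_2=0$.
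\end{proof}

\begin{lmm}\label{split}
Let $B/\Q$ be the product of a torus and an abelian variety. Let $\mathcal E$ be an extension of $\one$ by $h_1(B)$ which lies in the Tannakian category generated by $1$-motives. If $H_\FOg(\mathcal E)$ splits, then so does $\mathcal E_{\Qb}$.
\end{lmm}
\begin{proof}
As an extension of Hodge structures, $\mathcal E$ is the realisation of the $1$-motive $M_z$ attached to a unique $z\in B(\C)\otimes\Q$ \cite[10.1.3]{Del74}. By (N2), $\mathcal E_\C\cong M_z$ as extensions of Nori motives. Conjugating this isomorphism shows that $z$ is fixed by $\operatorname{Aut}(\C/\Qb)$. A point of $B(\C)$ representing a non-zero multiple of $z$ then has countably many conjugates, so it is algebraic. By (N2) over $\Qb$ and (N1), we have $\mathcal E\cong M_z$ over some number field. Now (N3) shows that $M_z$ splits.
\end{proof}

In the next proof, the use of the weight grading to detect the unipotent radical is borrowed from Deligne's appendix to \cite{Jos14}.

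\begin{thr}\label{unip}
Let $M_1$ be any $1$-motive over $\Q$, let $P$ be a direct sum of pure motives, and put $M=M_1\oplus P$. Then $\GOg(M)$ contains the kernel $U$ of $\Gmot(M)\to\Gmot(\gr^WM)$.
\end{thr}
\begin{proof}
Put $\fo=\Lie\GOg(M)$ and $\fu=\Lie U\subset W_{-1}\End(M_{1,\dR})$. We may assume $\fu\neq0$. We identify representations of $\Gmot(M)$ with motives.

Let $w$ be the endomorphism of $\gr^WM$ which is multiplication by $i$ in weight $i$. The weight is a homomorphism to $\Z$ from the group generated by the eigenvalues of $\phi_p$. So the Zariski closure of the group generated by $\phi_p$ has a cocharacter which splits the weight filtration. Hence $w$ lifts to $\fo\otimes\Qb_p$ and therefore, being rational, to an element $\tilde w\in\fo$. Since $w$ commutes with $\Gmot(\gr^WM)$, the space $\mathfrak e=\fu\oplus\Q\tilde w$ is a subrepresentation of $\Lie\Gmot(M)$. It is an extension of $\one$ by $\fu$, and it embeds in $\End(M_{1,\dR})$.

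Put $\fn=[\fu,\fu]+(\fu\cap\fo)$. As $\fu$ is nilpotent, it suffices to prove that $\fn=\fu$. The group $U$ acts trivially on $\fu/[\fu,\fu]$, so this motive is the direct sum of its parts of weights $-1$ and $-2$. They are subquotients of the corresponding graded pieces of $M_1^\vee\otimes M_1$, which are the motives $h_1$ of an abelian variety and of a torus. The subspace $\fn/[\fu,\fu]$ is stable under $\GOg(M)$, and in particular graded. Lemma \ref{subobj} now shows that $\fn$ is a submotive of $\fu$ and that $\fu/\fn\cong h_1(B)$, with $B$ the product of an abelian variety and a torus.

The image of $\tilde w$ in $\mathcal E=\mathfrak e/\fn$ is fixed by $\GOg(M)$, because the conjugates of $\tilde w$ under this group differ from it by elements of $\fu\cap\fo$. So $\mathcal E_{\Qb}$ splits, by Lemma \ref{split}. The connected group $U$ therefore acts trivially on $\mathcal E$, which means that $[\tilde w,\fu]\subset\fn$. But the eigenvalues of $[\tilde w,-]$ on $\fu$ lie in $\{-1,-2\}$, so $\fu=[\tilde w,\fu]=\fn$.
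\end{proof}

\section{Full faithfulness and the analogue of the Tate conjecture}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\xi$ be an Ogus class of $M\in\cT_K$. We first reduce to $K=\Q$. Regarding $K$-varieties as $\Q$-varieties gives an exact functor $\Res:\CNM_K\to\CNM_\Q$, with $\Res(M'_K)=M'\otimes h^0(\operatorname{Spec}K)$. Each generator of $\cT_K$ is a direct summand of the base change of an object of $\cT_\Q$; for $1$-motives, use Weil restriction. Hence $\Res M\in\cT_\Q$. Its de\thinspace Rham realisation is the $\Q$-vector space $M_\dR$, with $\phi_p=\prod_{v\mid p}\phi_v$, so $\xi$ is an Ogus class of $\Res M$. If it comes from a morphism $\one\to\Res M$, then the composite $\one\to(\Res M)_K\to M$ realises to $\xi$.

So let $K=\Q$. There are a $1$-motive $M_1$ as in the statement and a motive $P$ of the form \eqref{P} such that $M\in\langle M_1\oplus P\rangle$. The factors of $J_1(N)$ attached to CM newforms are CM abelian varieties. So after enlarging $K'$, $C$ and the set of levels, we may also assume that $\gr^WM_1\in\langle P\rangle$.

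By Theorem \ref{unip}, $\xi$ lies in the submotive $M^U$, which belongs to $\langle P\rangle$. By Proposition \ref{borel}, it lies in the submotive of $M^U$ fixed by $\Gmot(P)^\circ$, and $\Gmot(P)^\circ_{\Qb}=\Gmot(P_{\Qb})$. This submotive is an Artin motive by (N1). Now (N3) shows that $\xi$ comes from a morphism $\one\to M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tate}]
Let $\xi$ be an Ogus class in $H^{2r}_\FOg(X)(r)$. Cycles can be pushed forward from a finite extension, so we are free to enlarge $K$. We may then regard $\xi$ as an Ogus class of $M_K$, where $M$ is a sum of Tate twists of tensor products of motives $W^\circ(N_s,k_s)$. Let $P$ be the corresponding motive \eqref{P}, with $C=0$.

By Theorem \ref{main}, $\xi$ comes from a morphism of Nori motives. So it is rational in Betti cohomology and fixed by $\Gmot(P_{\Qb})$. By Proposition \ref{borel} it is fixed by a Borel subgroup of $\bH$, and hence by $\bH$.

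By Lemma \ref{twist}(1), the space $M_\dR\otimes\Qb$ is algebraically isomorphic to a sum of Tate twists of tensor products of the $V_{f_i}$. By the first fundamental theorem of invariant theory for $\SL_2$, the $\bH$-invariants in such a space are spanned by products of the alternating tensors of Lemma \ref{twist}(2). Thus $\xi$ is a $\Qb$-linear combination of cycle classes. Since $\xi$ and these classes are rational in Betti cohomology, the coefficients can be chosen in $\Q$.
\end{proof}

\begin{rmk}
Over $\Qb$, the homological motive of the elliptic modular surface over $X_1(N)$ is the sum of $W(N,2)$, $W(N,2)(-1)$, $W(N,3)$ and some Tate motives \cite{Shi72,Sch90}. The level of a CM newform is divisible by the discriminant of an imaginary quadratic field, hence by $4$ or by a prime $\equiv3\bmod4$. So $W(N,k)=W^\circ(N,k)$ when all prime factors of $N$ are $\equiv1\bmod4$. This gives the example in the introduction.
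\end{rmk}

\begin{thebibliography}{99}

\bibitem{And21} Y. Andr\'e, \emph{A note on $1$-motives}, Int. Math. Res. Not. (2021), no. 3.

\bibitem{ABVB} F. Andreatta, L. Barbieri-Viale and A. Bertapelle, \emph{Ogus realization of $1$-motives}, J. Algebra 487 (2017); arXiv:1610.04341.

\bibitem{AB15} J. Ayoub and L. Barbieri-Viale, \emph{Nori $1$-motives}, Math. Ann. 361 (2015).

\bibitem{Bos01} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).

\bibitem{BG03} A. Brown and E. Ghate, \emph{Endomorphism algebras of motives attached to elliptic modular forms}, Ann. Inst. Fourier 53 (2003).

\bibitem{CDT} F. Calegari, V. Dimitrov and Y. Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025).

\bibitem{CLM} B. Chiarellotto, C. Lazda and N. Mazzari, \emph{The filtered Ogus realisation of motives}, arXiv:1808.03146.

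\bibitem{CM} B. Chiarellotto and N. Mazzari, \emph{Extensions of filtered Ogus structures}, arXiv:1912.08091.

\bibitem{Del74} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem{DI} F. Diamond and J. Im, \emph{Modular forms and modular curves}, in Seminar on Fermat's Last Theorem, CMS Conf. Proc. 17 (1995).

\bibitem{HMS} A. Huber and S. M\"uller-Stach, \emph{Periods and Nori motives}, Springer, 2017.

\bibitem{Joc82} N. Jochnowitz, \emph{A study of the local components of the Hecke algebra mod $l$}, Trans. Amer. Math. Soc. 270 (1982).

\bibitem{Jos14} P. Jossen, \emph{On the Mumford--Tate conjecture for $1$-motives}, Invent. Math. 195 (2014).

\bibitem{Kat77} N. Katz, \emph{A result on modular forms in characteristic $p$}, in Modular functions of one variable V, Lecture Notes in Math. 601 (1977).

\bibitem{KM74} N. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

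\bibitem{KS} M. Kazalicki and A. J. Scholl, \emph{Modular forms, de Rham cohomology and congruences}, Trans. Amer. Math. Soc. 368 (2016); arXiv:1301.5876.

\bibitem{Maz73} B. Mazur, \emph{Frobenius and the Hodge filtration (estimates)}, Ann. of Math. 98 (1973).

\bibitem{Ogu82} A. Ogus, \emph{Hodge cycles and crystalline cohomology}, in Hodge cycles, motives, and Shimura varieties, Lecture Notes in Math. 900 (1982).

\bibitem{PZ} V. Pa\c{s}ol and W. Zudilin, \emph{Magnetic (quasi-)modular forms}, arXiv:2009.14609.

\bibitem{Poh68} H. Pohlmann, \emph{Algebraic cycles on abelian varieties of complex multiplication type}, Ann. of Math. 88 (1968).

\bibitem{Rib77} K. Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, in Modular functions of one variable V, Lecture Notes in Math. 601 (1977).

\bibitem{Rib80} K. Ribet, \emph{Twists of modular forms and endomorphisms of abelian varieties}, Math. Ann. 253 (1980).

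\bibitem{Sal23} P. Salberger, \emph{Counting rational points on projective varieties}, Proc. London Math. Soc. 126 (2023).

\bibitem{Sch85} A. J. Scholl, \emph{Modular forms and de Rham cohomology; Atkin--Swinnerton-Dyer congruences}, Invent. Math. 79 (1985).

\bibitem{Sch90} A. J. Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).

\bibitem{Ser81} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981).

\bibitem{Shi72} T. Shioda, \emph{On elliptic modular surfaces}, J. Math. Soc. Japan 24 (1972).

\bibitem{Tan18} Y. Tang, \emph{Cycles in the de Rham cohomology of abelian varieties over number fields}, Compos. Math. 154 (2018); arXiv:1510.01357.

\bibitem{Ord26} \emph{A positive proportion of primes are ordinary for Ramanujan's discriminant}, preprint (2026), arXiv:2612.16169.

\end{thebibliography}

\end{document}
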